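\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,fullpage,thm-restate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\ints}[1]{\llbracket #1 \rrbracket}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hop}{hop}
\DeclareMathOperator{\sav}{sav}
\DeclareMathOperator{\tr}{tr}

\title{A Sharp Threshold for Folklore Sampling in Exact Hopsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study exact hopsets: if we may add $p$ distance-preserving edges to an $n$-vertex graph, how few edges can we guarantee on a shortest path between every pair? Folklore sampling gives hopbound $\tO(n/\sqrt p)$. Bodwin and Hoppenworth [FOCS 2023] proved that this is essentially optimal for arbitrary weights, and asked whether it is optimal for unweighted graphs.

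We show that for integer weights in $\{1,\dots,W\}$ the answer changes at $p=(nW)^{2/3}$. The following results hold for both directed and undirected graphs:
\begin{itemize}
\item For $p\le n$, folklore sampling can be improved by a polynomial factor if and only if $p$ exceeds $(nW)^{2/3}$ by a polynomial factor. In particular, linear-size exact hopsets break the $\sqrt n$ barrier precisely when $W\le n^{1/2-\Omega(1)}$.
\item Every unweighted graph has a linear-size exact hopset with hopbound $n^{4/9+o(1)}$.
\item For unweighted graphs, the bound $n/\sqrt p$ is optimal up to size $\Theta(n^{2/3})$, and polynomially suboptimal at every size between $n^{2/3+\eps}$ and $n^{2-\eps}$.
\end{itemize}
The lower bound adapts the shortcut set construction of Vassilevska Williams, Xu and Xu [SODA 2024]. Our main contribution is the upper bound, which shows that the weights implicit in that construction are essentially as small as possible. Its proof encodes a family of shortest paths as a matrix polynomial and applies complex analysis on the unit disc.
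\end{abstract}

\section{Introduction}

Parallel, distributed and dynamic shortest path algorithms often pay for each edge of a path in turn. A standard remedy is to add a small set of edges first, so that every distance is realized by a path with few edges \cite{UY91,KS97,Coh00}. An \emph{exact hopset} of a graph $G$ with \emph{hopbound} $\beta$ is a set $H$ of edges $(u,v)$, each of weight $\dist_G(u,v)$, such that every reachable pair has a shortest path with at most $\beta$ edges in $G\cup H$. Thorup's \emph{shortcut sets} \cite{Tho92} are the analogue for reachability.

The folklore construction \cite{UY91} samples $\sqrt p$ vertices and joins every pair of them. It uses $p$ edges and has hopbound $\tO(n/\sqrt p)$.\footnote{$\tO$ and $\tOm$ hide polylogarithmic factors in $n$.} Kogan and Parter \cite{KP22a} improved it polynomially for shortcut sets and for $(1+\eps)$-approximate hopsets, and Bernstein and Wein \cite{BW23} strengthened the latter result. For exact hopsets, Bodwin and Hoppenworth \cite{BH23} showed that no polynomial improvement is possible in general.

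Their lower bound depends on finely tuned edge weights. For unweighted graphs and linear size, the lower bound has risen from $n^{1/5-o(1)}$ \cite{KP22b} to $\tOm(n^{1/4})$ \cite{BH23} and then to $\Omega(n^{2/7})$ \cite{HXX25}. Bodwin and Hoppenworth asked whether the upper bound $\sqrt n$ can be polynomially improved in this case \cite[Open Question 2]{BH23}.

The size of the weights also matters for shortcut sets. Vassilevska Williams, Xu and Xu \cite{VXX24} prove their $\Omega(n^{1/4})$ shortcut lower bound on a grid of dimensions about $r\times r\times r^2$. The first two coordinates form a weighted graph on which folklore sampling is optimal, and the third coordinate records the accumulated weight. A weighted graph that was equally hard and had smaller weights would be a natural route to a higher shortcut lower bound.

Both problems lead to the same question:

\begin{center}
\emph{Question: How large must the edge weights be for folklore sampling to be optimal?}
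\end{center}

\subsection{Our Results}

We answer this question for every size $p\le n$. Throughout, graphs may be directed or undirected, and weights lie in $[W]=\{1,\dots,W\}$.

\begin{restatable}{theorem}{Threshold}\label{thm:threshold}
Fix $\eps>0$. If $(nW)^{2/3}n^{\eps}\le p\le n$, then every $n$-vertex graph with weights in $[W]$ has an exact hopset of size at most $p$ and hopbound $O\big(n^{-\eps^2/6}\cdot n/\sqrt p\big)$.
\end{restatable}

A weighted version of the construction in \cite{VXX24} shows that $(nW)^{2/3}$ is the correct threshold.

\begin{restatable}{theorem}{Lower}\label{thm:lower}
There is a constant $c>0$ with the following property. If $1\le p\le c(nW)^{2/3}$, then some $n$-vertex graph with weights in $[W]$ requires hopbound $\Omega(n/\sqrt p)$ from every exact hopset of size at most $p$. The graph can be taken undirected or directed acyclic.
\end{restatable}

At linear size, weights $O(\sqrt n)$ therefore force hopbound $\Omega(\sqrt n)$, while weights up to $n^{1/2-\eps}$ always allow hopbound $n^{1/2-\Omega(\eps^2)}$. For unweighted graphs we obtain a larger improvement, which answers the question of \cite{BH23}.

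\begin{restatable}{theorem}{Unweighted}\label{thm:unweighted}
Fix $\eps>0$. For $n\le p\le n^2$, every unweighted $n$-vertex graph has an exact hopset of size at most $p$ and hopbound $O\big(n^{\eps}(n^2/p)^{4/9}\big)$. In particular, $n$ edges give hopbound $O(n^{4/9+\eps})$.
\end{restatable}

Together these theorems cover every polynomial size for unweighted graphs. The folklore exponent is optimal for $p\le cn^{2/3}$, and it is not optimal for $n^{2/3+\eps}\le p\le n^{2-\eps}$. Both upper bounds are special cases of one tradeoff.

\begin{restatable}{theorem}{Tradeoff}\label{thm:tradeoff}
Fix $q\in[2,3]$ and $\eps>0$. Let $1\le p\le n^2$ and $W\le n$, and put $D=n/\sqrt p$ and $\bar p=\min\{p,n^2/p\}$. Every $n$-vertex graph with weights in $[W]$ has an exact hopset of size at most $p$ and hopbound
\[
O\Big(n^{\eps}\cdot D\cdot \bar p^{\,1/q-1/2}\cdot (DW)^{(q-1)(q-2)/q^2}\Big).
\]
\end{restatable}

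Our bounds are existential, and three questions remain open. We do not determine the optimal hopbound above the threshold. For $p>n$, Theorem~\ref{thm:tradeoff} improves on folklore sampling only when $W$ is polynomially below $n/\sqrt p$, which leaves a gap to Theorem~\ref{thm:lower}. Finally, we do not determine the optimal diameter of linear-size shortcut sets.

\section{Technical Overview}

\subsection{Previous Works}

The lower bounds of \cite{BH23,VXX24} use a family of critical paths and a potential equal to the total number of hops on them. The paths may overlap, provided that no single new edge lowers the potential by much. At linear size this means that, of the paths through a vertex, at most about a $1/g$ fraction share any given stretch of $g$ edges.

Greedy constructions \cite{BRR10,BBB25} use the same potential in the other direction. They add edges while the potential drops quickly. If they get stuck, the remaining paths have small overlaps, and counting pairs of vertices shows that such paths have $\tO(\sqrt n)$ hops. This count does not involve the weights, so by \cite{BH23} it cannot give a better exponent.

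In a planar graph one can see why large weights are needed. Suppose that $r$ sources and $r$ sinks lie on the two sides of a strip, and that every crossing pair of shortest paths strictly improves when uncrossed. Their distance matrix is then strictly Monge, and summing $\Theta(r^2)$ integer inequalities shows that some distance is $\Omega(r^2)$. A general graph offers no ordering of the sources and sinks along which to sum.

\subsection{Our Approach}

We count triangles in place of pairs. A triangle consists of path segments $u\leadsto x$, $x\leadsto v$ and $u\leadsto v$. Its \emph{slack} is $\dist(u,x)+\dist(x,v)-\dist(u,v)\ge0$, and it is \emph{tight} if the slack is zero. Many tight triangles through $x$ give a small star of new edges around $x$ that shortens many paths. So it suffices to prove that long paths with small distances form many tight triangles.

Following the classical encoding of distances as exponents \cite{Yuv76}, let $A(z)_{uv}$ be $z^{\dist(u,v)}$ times the normalized number of paths that visit $u$ and later $v$. For $|z|=1$, the trace $\tr(A^2A^*)$ is the generating function of triangles by slack. It is a polynomial in $z$ whose constant term counts the tight triangles. Moreover, $A+A^*$ is positive semidefinite apart from its missing diagonal, because each path contributes a matrix of rank one.

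Here is a heuristic version of the argument, for an acyclic graph and with the diagonal ignored. Write $A=S+iY$ with $S\succeq0$ and $Y$ Hermitian. From $\tr A^3=0$ we get $\tr(SY^2)=\frac13\tr S^3$, and hence
\[
\tr(A^2A^*)=\tfrac43\tr S^3+4i\tr(S^2Y).
\]
By Cauchy--Schwarz, this number has argument at most $\pi/3$ in absolute value. Its product with $(1-z)^{-1/3}$ therefore has nonnegative real part. The mean of the product over the circle is the constant term. If all paths have length at most $L$, then the arc within $1/L$ of $z=1$ already shows that about an $L^{-2/3}$ fraction of the triangles are tight. This gives the exponent $4/9$.

The sharp threshold requires replacing the cube by a power $q$ close to $2$. For this we use the method of subharmonic minorants, due to Pichorides \cite{Pic72} for conjugate functions. Related inequalities for triangular operators go back to Matsaev, Gohberg and Krein; see \cite{GK70}. We pass from scalars to matrices with the tracial joint spectral measure of Hein\"avaara \cite{Hei23}. The resulting proof also handles cycles and the diagonal.

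Section~\ref{sec:ineq} proves the inequality, Section~\ref{sec:hopset} constructs the hopsets, and Section~\ref{sec:lower} proves the lower bound.

\section{Preliminaries}

We write $[N]=\{1,\dots,N\}$ and $\ints N=\{0,\dots,N-1\}$. In the upper bounds, an undirected edge is treated as two directed edges. For a set $H$ of hopset edges, $\hop_H(s,t)$ is the least number of edges on a shortest $s\leadsto t$ path in $G\cup H$. Adding $H$ changes no distance and keeps all weights positive integers. The \emph{position} of a vertex on a shortest path $P$ is its distance from the first vertex $s_P$.

For a square complex matrix $A$, let $\Re A=(A+A^*)/2$ and $\Im A=(A-A^*)/2i$. The operator norm is $\|A\|$ and the Frobenius norm is $\|A\|_F$. We write $\oint$ for the average over the unit circle. Apart from textbook analysis, we use one external result. It is stated in \cite{Hei23} for real linear combinations of two Hermitian matrices, which we take to be $\Re A$ and $\Im A$.

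\begin{theorem}[{\cite[Theorem 1.4]{Hei23}}]\label{thm:hei}
For every square complex matrix $A$ there is a positive measure $\mu$ on $\mathbb C$ with the following property. Let $f:\mathbb R\to\mathbb R$ be measurable, with $f(0)=0$ and $f(t)/t$ locally integrable. Then for every $\kappa\in\mathbb C$,
\[
\int f(\Re(\kappa\zeta))\,d\mu(\zeta)=\int_0^1\frac{1-s}{s}\,\tr f\big(s\Re(\kappa A)\big)\,ds.
\]
\end{theorem}

\section{An Inequality for Shortest Paths}\label{sec:ineq}

Let $G$ have positive integer weights. Let $X$ be a finite set of \emph{copies} of vertices of $G$, where a vertex may have several copies and distances are inherited from $G$. Let $\cP$ be a family of shortest paths of length at most $L$, for an integer $L\ge1$. Each $P\in\cP$ comes with a set $M_P\subseteq X$ of \emph{marks}, which are copies of distinct vertices of $P$. Given a normalization $B>0$, define
\[
\nu_u=\frac1B\,\#\{P:u\in M_P\},\qquad
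N_{uv}=\frac1B\,\#\{P:u,v\in M_P,\ u\text{ strictly before }v\}.
\]
We compare the three quantities
\[
\Lambda=\frac1{B|X|}\sum_{P}|M_P|^2,\qquad
Q=\sum_{u,v}N_{uv}^2,\qquad
T=\sum_{\substack{u,x,v\\ \dist(u,x)+\dist(x,v)=\dist(u,v)}}N_{ux}N_{xv}N_{uv}.
\]
They measure the number of marks per path, the overlap between paths, and the tight triangles.

\begin{prop}\label{prop:ineq}
Fix $2<q<3$ and $\gamma>(q-1)(q-2)/q$. If $\nu_u\le2$ for all $u\in X$, then
\[
\Lambda^q=O\big(1+L^{\gamma}(Q+T)\big).
\]
\end{prop}

Decreasing $\gamma$ strengthens the claim, so assume $\gamma\le q-2$. Put $\theta=1-\gamma\in(0,1)$ and $\alpha_0=\theta\pi/(2q)$. Then
\begin{equation}\label{eq:theta}
3\le q+\theta<4\qquad\text{and}\qquad \theta+\frac{(q-1)(q-2)}{q}<1.
\end{equation}
Constants in this section depend only on $q$ and $\gamma$. Powers use the principal branch. We need the two functions
\[
g(\zeta)=\zeta^2(2+\zeta)^{q-3}\quad(\Re\zeta>-2),\qquad
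U(re^{i\psi})=r^q\cos\big(q(\pi-|\psi|)\big)\quad(|\psi|\le\pi).
\]

\subsection{A Scalar Inequality}

\begin{lemma}\label{lem:scalar}
There are constants $a\in\mathbb R$ and $b,c,C>0$ such that, whenever $\Re\zeta\ge-1$ and $|\arg\omega|\le\alpha_0$,
\[
\Re\big(\omega^qg(\zeta)\big)\Re\zeta\ \ge\ c|\omega\zeta|^q+a\Re\big(\omega^qg(\zeta)\zeta\big)+b\,U(\omega\zeta)-C|\omega|^q|\zeta|^2.
\]
\end{lemma}

\begin{proof}
We begin with a trigonometric estimate. Let
\[
f(\psi)=\cos\big((q-2)\psi+2\alpha_0\big),\qquad \psi_2=\frac\pi2+\alpha_0,\qquad \psi_1=\psi_2-\frac\pi q.
\]
By \eqref{eq:theta}, $q\psi_1=(q+\theta-2)\pi/2$ lies in $[\pi/2,\pi)$. At $\psi=(\psi_1+\psi_2)/2$, the argument of the cosine in $f$ equals $\frac\pi2\big(\theta+(q-1)(q-2)/q\big)<\frac\pi2$. Hence $f>0$ and $f'<0$ on $[0,(\psi_1+\psi_2)/2]$. Define
\[
f_0(\psi)=f(\psi_1)\cos q(\psi-\psi_1)+\frac{f'(\psi_1)}q\sin q(\psi-\psi_1).
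\]
When $f_0$ is expanded in $\cos q\psi$ and $\sin q\psi$, the coefficient of $\sin q\psi$ is $f(\psi_1)\sin q\psi_1+q^{-1}f'(\psi_1)\cos q\psi_1>0$. Since $f''+q^2f=4(q-1)f$, we have
\[
f(\psi)-f_0(\psi)=\frac{4(q-1)}q\int_{\psi_1}^{\psi}\sin\big(q(\psi-t)\big)f(t)\,dt.
\]
This is positive for $0\le\psi<\psi_1$, because $q\psi_1<\pi$ and $f>0$ there. For $\psi_1<\psi\le\psi_2$, pair up the interior points $t<t'$ with $t+t'=\psi_1+\psi$. Then $\sin q(\psi-t)\ge\sin q(\psi-t')>0$, since the two arguments sum to at most $\pi$. Also $f(t)>0$, and
\[
f(t)+f(t')=2f\Big(\frac{\psi_1+\psi}2\Big)\cos\frac{(q-2)(t'-t)}2>0.
\]
Each pair thus contributes a positive amount. So $f>f_0$ on $[0,\psi_2]\setminus\{\psi_1\}$, with equality at $\psi_1$. Subtract a small positive multiple of $\cos q(\psi-\psi_1)$ from $f_0$. This makes the inequality strict everywhere and keeps the coefficient of $\sin q\psi$ positive. We obtain $a_1\in\mathbb R$ and $b_1,c_1>0$ with
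\begin{equation}\label{eq:trig}
f(\psi)\ge c_1+a_1\cos q\psi+b_1\sin q\psi\qquad(0\le\psi\le\psi_2).
\end{equation}

By homogeneity in $|\omega|$, we may assume $\omega=e^{i\alpha}$. Let $\eta=e^{i\varphi}$ with $|\varphi|\le\pi/2$, and put $\psi=\varphi+\alpha$, so that $|\psi|\le\psi_2$. Then
\[
2\Re(\omega^q\eta^{q-1})\Re\eta=\cos q\psi+\cos\big((q-2)\psi+2\alpha\big)\ge\cos q\psi+f(|\psi|),
\]
where we used $(q-2)\psi_2+2\alpha_0=(q+\theta-2)\pi/2<\pi$. Moreover $U(e^{i\psi})=\cos\pi q\,\cos q\psi+\sin\pi q\,\sin q|\psi|$, and $\sin\pi q>0$. So \eqref{eq:trig} and homogeneity in $|\eta|$ give $a\in\mathbb R$ and $b,c>0$ with
\begin{equation}\label{eq:homog}
\Re(\omega^q\eta^{q-1})\Re\eta\ge c|\eta|^q+a\Re(\omega^q\eta^q)+b\,U(\omega\eta)\qquad(\Re\eta\ge0).
\end{equation}

If $|\zeta|\le4$, every term in the lemma is $O(|\zeta|^2)$, so a large $C$ suffices. If $|\zeta|>4$, apply \eqref{eq:homog} with $\eta=\zeta+2$. We have $g(\zeta)=\eta^{q-1}+O(|\zeta|^{q-2})$, and $U$ is $O(r^{q-1})$-Lipschitz on the disc of radius $r$. Each term of \eqref{eq:homog} therefore differs from the corresponding term of the lemma by $O(|\zeta|^{q-1})=O(|\zeta|^2)$.
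\end{proof}

\subsection{From Scalars to Matrices}

For a square matrix $M$, let $\cU(M)=\sum_jU(\lambda_j)$, where the $\lambda_j$ are the eigenvalues of $M$ with multiplicity. Put $E(\zeta)=(1-\zeta)e^{\zeta+\zeta^2/2}$. We use the classical identity
\begin{equation}\label{eq:Urep}
U(\zeta)=\frac{q\sin\pi q}{\pi}\int_0^\infty\ln|E(\zeta/t)|\,t^{q-1}\,dt.
\end{equation}
For negative $\zeta$, integration by parts reduces it to $\int_0^\infty x^{2-q}(1+x)^{-1}dx=\pi/\sin\pi q$. The general case follows by continuing $\ln E$ analytically to $\mathbb C\setminus[0,\infty)$, and then by continuity. The integral of the absolute value of the integrand is $O(|\zeta|^q)$.

\begin{lemma}\label{lem:transfer}
Let $S=\Re A\succeq-I$, and let $\mu$ be the measure from Theorem~\ref{thm:hei}. Then:
\begin{enumerate}
\item $\mu$ is supported on a bounded subset of $\{\Re\zeta\ge-1\}$.
\item $\int|\zeta|^2d\mu=\|A\|_F^2/6$ and $\int|\zeta|^qd\mu\ge\|S\|^q/12$.
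\item $\int g(\zeta)\Re\zeta\,d\mu=\int_0^1(1-s)\tr(g(sA)S)\,ds$ and $\int g(\zeta)\zeta\,d\mu=\int_0^1(1-s)\tr(g(sA)A)\,ds$.
\item $\int U(\omega\zeta)\,d\mu\ge\cU(\omega A)/(q(q+1))$ for every $\omega\in\mathbb C$.
\end{enumerate}
\end{lemma}

\begin{proof}\
\begin{enumerate}
\item Let $t>0$ be at least the largest eigenvalue of $\Re(\kappa A)$. Taking $f$ to be the indicator of $(t,\infty)$ gives $\mu\{\Re(\kappa\zeta)>t\}=0$. Use $\kappa=\pm1,\pm i$.

\item Take $f(x)=x^2$ with $\kappa=1,i$, and then $f(x)=|x|^q$ with $\kappa=1$.

\item For integers $k\ge1$ and real $x,y$, the choice $f(t)=t^k$ gives
\[
\int(x\Re\zeta+y\Im\zeta)^kd\mu=\frac{\tr(xS+y\Im A)^k}{k(k+1)}.
\]
Both sides are polynomials in $(x,y)$. Evaluate them and their $x$-derivatives at $(1,i)$. This proves both identities with $\zeta^{k-1}$ in place of $g$. By Runge's theorem, $g$ is a locally uniform limit of polynomials on $\{\Re\zeta>-2\}$. We may pass to the limit by item 1, since $\int|\zeta|\,d\mu<\infty$ (take $f(x)=|x|$) and the spectra of the matrices $sA$ lie in a compact subset of this half-plane.

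\item Let $\mathbb E_y$ denote integration against the density $1/(\pi(1+y^2))$ on $\mathbb R$. Every nonzero polynomial $F$ satisfies $\mathbb E_y\ln|F(y)|\ge\ln|F(i)|$, with equality if its roots are real. This follows by applying the Poisson formula to each linear factor. Fix $\kappa\in\mathbb C$ and let $M=\kappa A$. Theorem~\ref{thm:hei} with $f(x)=\ln|1-x|$ gives
\begin{align*}
\int\ln|1-\kappa\zeta|\,d\mu
&=\mathbb E_y\int\ln\big|1-\Re(\kappa\zeta)-y\Im(\kappa\zeta)\big|\,d\mu\\
&=\int_0^1\frac{1-s}s\,\mathbb E_y\ln\big|\det\big(I-s(\Re M+y\Im M)\big)\big|\,ds\\
&\ge\int_0^1\frac{1-s}s\ln|\det(I-sM)|\,ds.
\end{align*}
The value of $f$ at $1$ is irrelevant, since the theorem gives measure zero to lines that avoid the origin. To justify exchanging the integrals, apply the theorem to $|f|$. For fixed $M$ the result is $O(\ln^2(2+|y|))$, which has finite expectation.

The moment identity from item 3 handles the exponential factor of $E$ exactly. Hence
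\[
\int\ln|E(\kappa\zeta)|\,d\mu\ge\int_0^1\frac{1-s}s\ln|\det E(s\kappa A)|\,ds.
\]
Set $\kappa=\omega/t$, integrate against $t^{q-1}dt$, and use \eqref{eq:Urep} and $\int_0^1(1-s)s^{q-1}ds=1/(q(q+1))$.\qedhere
\end{enumerate}
\end{proof}

We now average over the circle against the weight
\[
w(z)=\big(1-(1-1/L)z\big)^{-\theta}.
\]
It is analytic near the closed unit disc, with $w(0)=1$ and $|\arg w|\le\theta\pi/2$. On the circle we have $|w(z)|\le(|1-z|/2)^{-\theta}$, so $\oint|w|=O(1)$.

\begin{lemma}\label{lem:matrix}
Let $A(z)$ be a matrix polynomial with $A(0)=0$, such that $S(z)=\Re A(z)\succeq-I$ for $|z|=1$. Then for constants $c',C'>0$,
\[
c'\oint|w|\,\|S\|^q\ \le\ \Re\int_0^1(1-s)\oint w\tr\big(g(sA)S\big)\,ds+C'\oint|w|\,\|A\|_F^2.
\]
\end{lemma}

\begin{proof}
By the Poisson integral, $\Re A(z)\succeq-I$ on the whole closed disc. So $g(sA(z))$ is analytic there. Let $\omega=w^{1/q}$. For each $z$ on the circle, integrate Lemma~\ref{lem:scalar} against the measure of $A(z)$. Lemma~\ref{lem:transfer} gives
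\begin{align*}
\Re\int_0^1(1-s)\,w\tr(g(sA)S)\,ds\ \ge\ &\frac c{12}|w|\,\|S\|^q-\frac C6|w|\,\|A\|_F^2\\
&+a\Re\int_0^1(1-s)\,w\tr(g(sA)A)\,ds+\frac{b\,\cU(\omega A)}{q(q+1)}.
\end{align*}
Average over the circle. The function $w\tr(g(sA)A)$ is analytic and vanishes at $0$, so its average is zero. For each $t>0$, the function $\ln|\det E(\omega(z)A(z)/t)|$ is subharmonic and vanishes at $0$, so its average is nonnegative. By \eqref{eq:Urep}, $\oint\cU(\omega A)\ge0$.
\end{proof}

\subsection{Application: Counting Tight Triangles}

\begin{proof}[Proof of Proposition~\ref{prop:ineq}]
Assume $\Lambda\ge16$, as otherwise there is nothing to prove. Define the $X\times X$ matrix
\[
A(z)_{uv}=N_{uv}\,z^{\dist(u,v)},
\]
where the entry is zero if $N_{uv}=0$. Weights are positive, so $A(0)=0$. On the circle, $\|A(z)\|_F^2=Q$.

For $P\in\cP$, let $h_P(u)=\min\{\dist(s_P,u),L\}$. This is the position of $u$ when $u\in M_P$. Let $\one_P$ be the indicator vector of $M_P$. Let $Z_P$ be the diagonal matrix with entries $z^{h_P(u)}$, and put $\phi_P=Z_P^{-1}\one_P$. The distance from a mark of $P$ to a later one is the difference of their positions. Hence for $|z|=1$,
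\begin{equation}\label{eq:psd}
S(z)=\frac1{2B}\sum_P\phi_P\phi_P^*-\frac12\operatorname{diag}(\nu)\ \succeq\ -I.
\end{equation}
So Lemma~\ref{lem:matrix} applies, and its last term is $O(Q)$. We estimate the other two terms.

\paragraph{The left side.}
Let $z=e^{i\xi}$ with $|\xi|\le1/L$. Every nonzero entry of $\phi_P$ has real part at least $\cos1>1/2$. Testing \eqref{eq:psd} on the all-ones vector gives $\|S(z)\|\ge\Lambda/8-1\ge\Lambda/16$. On this arc $|w|\ge(L/2)^\theta$. Therefore
\[
\oint|w|\,\|S\|^q=\Omega(L^{\theta-1}\Lambda^q)=\Omega(L^{-\gamma}\Lambda^q).
\]

\paragraph{The trace term.}
The matrix $A_P(z)=Z_PA(z)Z_P^{-1}$ has entries $N_{uv}z^{h_P(u)+\dist(u,v)-h_P(v)}$. The exponents are nonnegative by the triangle inequality, so $A_P$ is a matrix polynomial. On the circle it is unitarily equivalent to $A$. Hence $\Re A_P\succeq-I$ on the closed disc.

On the circle, $\phi_P^*g(sA)\phi_P=\one_P^{\top}g(sA_P)\one_P$, and the right side extends analytically to the disc. Write $K_P=A_P(0)$. We substitute \eqref{eq:psd} and use the mean value property. The diagonal part contributes nothing because $g(sA(0))=0$, so
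\[
\oint w\tr\big(g(sA)S\big)=\frac1{2B}\sum_P\one_P^{\top}g(sK_P)\one_P.
\]
The matrix $Y=2I+sK_P$ satisfies $\Re Y\succeq I$, so $\|(tI+Y)^{-1}\|\le1/(t+1)$ for $t\ge0$. The formula $Y^{-\sigma}=\frac{\sin\pi\sigma}\pi\int_0^\infty t^{-\sigma}(tI+Y)^{-1}dt$ with $\sigma=3-q$ then gives $\|Y^{q-3}\|\le1$. Since $g(sK_P)=s^2K_PY^{q-3}K_P$, we get
\[
\big|\one_P^{\top}g(sK_P)\one_P\big|\le\tfrac12\big(\|K_P^{\top}\one_P\|^2+\|K_P\one_P\|^2\big).
\]

The $x$-th entry of $K_P^{\top}\one_P$ is the sum of $N_{ux}$ over the marks $u\in M_P$ with $h_P(u)+\dist(u,x)=h_P(x)$. If $u$ and a later mark $u'$ both satisfy this equation, then $\dist(u,x)=\dist(u,u')+\dist(u',x)$, so $(u,u',x)$ is a tight triangle. Expanding the square gives
\[
\frac1B\sum_P\|K_P^{\top}\one_P\|^2\le\sum_{u,x}\nu_uN_{ux}^2+2T\le2Q+2T.
\]
The same bound holds for $K_P\one_P$, where two marks $v$ before $v'$ give the tight triangle $(x,v,v')$. The trace term is thus at most $Q+T$. Lemma~\ref{lem:matrix} now yields $L^{-\gamma}\Lambda^q=O(Q+T)$.
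\end{proof}

\section{Hopset Construction}\label{sec:hopset}

We first handle the pairs at distance at most $L$, for an integer $1\le L\le n^2$. We do not assume that shortest paths are unique.

\subsection{Construction of \texorpdfstring{$H$}{H} with Path Set \texorpdfstring{$\cP$}{P}}

\paragraph{Edge set $H$.}
Fix a target $\beta\ge1$ and put $p_0=p/(1+3\ln n)$. Call a pair $(s,t)$ \emph{long} if $\dist(s,t)\le L$ and $\hop_H(s,t)>\beta$. For a set $F$ of hopset edges, define
\[
\Phi=\sum_{(s,t)\text{ long}}\hop_H(s,t),\qquad
\sav(F)=\sum_{(s,t)\text{ long}}\big(\hop_H(s,t)-\hop_{H\cup F}(s,t)\big).
\]
Start with $H=\varnothing$. While some $F$ has $\sav(F)>|F|\,\Phi/p_0$, add it to $H$.

Each step has $|F|<p_0$ and multiplies $\Phi$ by at most $e^{-|F|/p_0}$. Initially $\Phi\le n^3$, and $\Phi\ge1$ before the last step. So the process stops with $|H|\le3p_0\ln n+p_0=p$.

Suppose that some long pair remains. We will deduce an upper bound on $\beta$. Put
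\[
n_0=\min\{p_0,n\},\qquad \rho=n_0/p_0\le1,\qquad B=\Phi/n_0.
\]
The stopping condition says that
\begin{equation}\label{eq:stop}
\sav(F)\le\rho B|F|\qquad\text{for every }F.
\end{equation}
Joining one long pair directly saves at least one hop, so $B\ge1$.

\paragraph{Path set $\cP$.}
For each long pair, choose a shortest path in $G\cup H$ with the fewest edges. These paths form $\cP$, and $|\cP|\le\Phi/\beta$.

\paragraph{Marks.}
The edges of a path may have very different lengths. We choose the marks so that distance controls the number of hops. Fix a small constant $\delta>0$, let $R=\lceil n^\delta\rceil$, and let $J=O(1/\delta)$ be least with $R^J>L$. A distance $d$ has \emph{scale} $j$ if $R^j\le d<R^{j+1}$.

The \emph{candidates} on a path are its first vertex and every third vertex after it. Their total number is between $\Phi/3$ and $\Phi$. For a candidate at position $y$ and each $j\in\ints J$, count all vertices of its path with position in $[y,y+R^j)$, and round the count down to a power of two. The resulting vector is the \emph{type} of the candidate. There are at most $(1+\log_2n)^J$ types. Let $(k_0,\dots,k_{J-1})$ be the most common type, and mark the candidates that have it. The total number $m$ of marks satisfies $\tOm(\Phi)\le m\le\Phi$.

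\paragraph{Copies $X$.}
At each vertex, split the paths that mark it into as few groups of size at most $\lceil B\rceil$ as possible. Give each group its own copy of the vertex. In the notation of Section~\ref{sec:ineq},
\[
\nu_u\le2,\qquad \sum_u\nu_u=m/B\le n_0,\qquad |X|\le n+m/B\le2n.
\]

\begin{lemma}\label{lem:marks}
For every $j\in\ints J$, the following hold.
\begin{enumerate}
\item Any $R^{j+1}$ consecutive positions of a path contain at most $2Rk_j$ marks.
\item If two marks of a path are at a distance of scale $j$, then replacing the subpath between them by at most two edges saves at least $k_j/3$ hops.
\item If $\dist(u,v)$ has scale $j$, then $N_{uv}\le3\rho/k_j$.
\item For each $x\in X$, the sums $\sum_{u:\,\dist(u,x)<R^{j+1}}N_{ux}$ and $\sum_{v:\,\dist(x,v)<R^{j+1}}N_{xv}$ are at most $2Rk_j\nu_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any $R^j$ consecutive positions contain fewer than $2k_j$ marks, by the type of the first mark among them. This gives item 1. Two marks as in item 2 are at least $k_j$ hops apart, by the type of the earlier one. They are also at least $3$ hops apart, and $\max\{3,k_j\}-2\ge k_j/3$. Item 3 follows from item 2 and \eqref{eq:stop} with $F=\{(u,v)\}$. For item 4, apply item 1 to each of the $B\nu_x$ paths that mark $x$.
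\end{proof}

Items 3 and 4 give
\begin{equation}\label{eq:Q}
Q\le\sum_{x}\sum_{j}\frac{3\rho}{k_j}\cdot2Rk_j\nu_x\le6JR\rho n_0.
\end{equation}
To bound $T$ we apply \eqref{eq:stop} to stars, in the spirit of the greedy construction of $2$-hop covers \cite{CHKZ03}.

\begin{lemma}\label{lem:T}
$T=O(J^2R^2\rho^2n_0)$.
\end{lemma}

\begin{proof}
Fix $x\in X$ and $j\in\ints J$. Let $E_P$ be the set of pairs $(u,v)$ of marks of $P$ such that $u$ is before $v$, $N_{ux}N_{xv}>0$, and $\dist(u,x)+\dist(x,v)=\dist(u,v)$ has scale $j$. Then $T$ is the sum over all $x$ and $j$ of
\[
T_{x,j}=\frac1B\sum_P\sum_{(u,v)\in E_P}N_{ux}N_{xv}.
\]
Let $V_P^-$ and $V_P^+$ be the sets of first and second coordinates of $E_P$. If $(u,v)\in E_P$, then some shortest path from $s_P$ visits $u$, $x$ and $v$ in this order. So $u$ has position $\dist(s_P,x)-\dist(u,x)$, and $v$ has position $\dist(s_P,x)+\dist(x,v)$.

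By Lemma~\ref{lem:marks}, at most $2Rk_i$ marks $u\in V_P^-$ have $\dist(u,x)$ of scale $i$, and each has $N_{ux}\le3\rho/k_i$. The same reasoning applies to $V_P^+$. With $K=6JR\rho$, we conclude that
\begin{equation}\label{eq:K}
\sum_{u\in V_P^-}N_{ux}\le K\qquad\text{and}\qquad\sum_{v\in V_P^+}N_{xv}\le K.
\end{equation}

Build a random star $F$ by independent choices. For each $u$ with $\dist(u,x)<R^{j+1}$, choose the edge $(u,x)$ with probability $N_{ux}/(2K)$. For each $v$ with $\dist(x,v)<R^{j+1}$, choose the edge $(x,v)$ with probability $N_{xv}/(2K)$. These probabilities are at most $1/4$. By Lemma~\ref{lem:marks}, $\mathbb E|F|\le2Rk_j\nu_x/K$.

For $(u,v)\in E_P$, consider the event that $u$ is the only chosen element of $V_P^-$ and $v$ is the only chosen element of $V_P^+$. By \eqref{eq:K}, it has probability at least $N_{ux}N_{xv}/(16K^2)$. For fixed $P$ these events are disjoint. In each of them, rerouting $P$ through $x$ keeps its length and saves at least $k_j/3$ hops. Taking expectations in \eqref{eq:stop} gives
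\[
\frac{k_j}3\cdot\frac{B\,T_{x,j}}{16K^2}\le\rho B\cdot\frac{2Rk_j\nu_x}K.
\]
Thus $T_{x,j}\le96KR\rho\,\nu_x$. Summing over $x$ and $j$ proves the lemma.
\end{proof}

Combining these bounds with Section~\ref{sec:ineq} gives the guarantee of the construction.

\begin{prop}\label{prop:bounded}
Fix $q\in[2,3]$ and $\eps>0$. Let $1\le p\le n^2$ and $1\le L\le n^2$, and put $D=n/\sqrt p$ and $\bar p=\min\{p,n^2/p\}$. Every $n$-vertex graph with positive integer weights has a set $H$ of at most $p$ hopset edges such that all pairs with $\dist(s,t)\le L$ satisfy
\[
\hop_H(s,t)=O\big(n^{\eps}\,D\,\bar p^{\,1/q-1/2}\,L^{(q-1)(q-2)/q^2}\big).
\]
\end{prop}

\begin{proof}
The exponents are continuous in $q$, so after adjusting $\eps$ we may assume $2<q<3$. Suppose that the construction with target $\beta$ leaves a long pair. By \eqref{eq:Q} and Lemma~\ref{lem:T},
\[
Q+T=O(R^2\rho n_0)=\tO(R^2\bar p).
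\]
By Cauchy--Schwarz,
\[
\Lambda\ge\frac{m}{B|X|}\cdot\frac{m}{|\cP|}=\tOm\Big(\frac{n_0\beta}{n}\Big)=\tOm\Big(\frac{\beta\sqrt{\bar p}}{D}\Big).
\]
Apply Proposition~\ref{prop:ineq} in $G\cup H$ with $\gamma=(q-1)(q-2)/q+\delta$. It gives
\[
\beta=\tO\big(D\,\bar p^{\,-1/2}\,(R^2\bar pL^{\gamma})^{1/q}\big).
\]
For small enough $\delta$, this is within the claimed bound. Any larger target leaves no long pair.
\end{proof}

\subsection{Application I: General Tradeoff}

Folklore sampling reduces all pairs to pairs at distance $\tO(DW)$.

\Tradeoff*

\begin{proof}
The claim is trivial for $p<2$. Otherwise fix one shortest path for each reachable pair. Sample $\lfloor\sqrt{p/2}\rfloor$ random vertices and join all reachable pairs among them. For some $k=O(D\ln n)$, with positive probability, the sample meets both the first $k$ and the last $k$ vertices of every fixed path with at least $2k$ vertices. Fix such a sample.

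Each reachable pair now has a shortest path made of at most one sampled edge and at most two subpaths of length at most $2kW$. All finite distances are at most $n^2$. Apply Proposition~\ref{prop:bounded} with budget $p/2$ and $L=\min\{2kW,n^2\}$ to shorten these subpaths.
\end{proof}

\subsection{Application II: The Threshold and Unweighted Graphs}

\Threshold*

\begin{proof}
Here $\bar p=p$ and $W\le n$. Write $DW=p^{\lambda}$. The assumptions give $1/2\le\lambda\le1-3\eps/2$. Put $y=(1-\lambda)/4\le1/8$, and choose $q\in[2,3]$ with $1/q=1/2-y$. Then
\[
\bar p^{\,1/q-1/2}(DW)^{(q-1)(q-2)/q^2}=p^{-(1-\lambda)y+2\lambda y^2}\le p^{-(1-\lambda)^2/8}\le p^{-9\eps^2/32}\le n^{-3\eps^2/16},
\]
where the last step uses $p\ge n^{2/3}$. Apply Theorem~\ref{thm:tradeoff} with $\eps^2/48$ in place of $\eps$.
\end{proof}

\Unweighted*

\begin{proof}
Here $\bar p=D^2$ and $W=1$. Theorem~\ref{thm:tradeoff} with $q=3$ gives hopbound $O(n^\eps D^{1-1/3+2/9})=O(n^\eps D^{8/9})$.
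\end{proof}

\section{Lower Bound Construction}\label{sec:lower}

The graph below is the base construction of \cite{VXX24}, with its last coordinate turned into edge weights. The bit-reversal ordering and the overlap bound come from that paper. The counting argument and the changes of scale follow \cite{BH23,VXX24}. We give the details in order to track the weights.

\subsection{Construction of \texorpdfstring{$G_r$}{Gr} with Critical Paths}

Let $r$ be a power of two. For $i\in\ints r$, let $\sigma_i$ be obtained by reversing the $\log_2r$ bits of $i$.

\paragraph{Vertex set.}
The vertices are the pairs $(i,x)$ with $i\in\ints{r+1}$ and $x\in\ints{2r}$. We call $i$ the layer.

\paragraph{Edge set.}
Join $(i,x)$ to $(i+1,x)$ by a \emph{straight} edge of weight $K$, and to $(i+1,x+1)$ by a \emph{diagonal} edge of weight $K+\sigma_i$, whenever these vertices exist. The integer $K\ge r$ is chosen below. The edges may be undirected, or all directed forward. There are at most $4r^2$ vertices and at most $4r^2$ edges.

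\paragraph{Critical paths.}
For each $x\in\ints r$ and $s\in[r]$, start at $(0,x)$ and leave layer $i$ by the diagonal edge exactly when $\sigma_i<s$. This gives $r^2$ paths, each with $r$ edges. Paths with the same $s$ are vertex-disjoint.

\begin{lemma}\label{lem:critical}
Each critical path is the unique shortest path between its endpoints. A path with $g\ge1$ edges lies in at most $4r/g$ critical paths.
\end{lemma}

\begin{proof}
Fix $s$, put $t=s-1/2$, and define $h(i,x)=Ki+tx-\sum_{j<i}\max\{t-\sigma_j,0\}$. From layer $i$ to layer $i+1$, the value of $h$ increases by $K-\max\{t-\sigma_i,0\}$ on a straight edge and by $K+\min\{t,\sigma_i\}$ on a diagonal edge. Each increase is positive and at most the edge weight. Equality holds exactly for the edge prescribed by $s$. A backward step decreases $h$. So the critical path is the only path between its endpoints whose length equals the total increase of $h$, and all others are longer.

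Any $g$ consecutive indices contain an aligned dyadic block of size $b>g/4$. On this block, $\sigma$ runs through a full residue class modulo $r/b$. Two values of $s$ that make the same choices on the block therefore differ by less than $r/b$. This leaves at most $r/b\le4r/g$ values of $s$, and each contributes at most one path.
\end{proof}

\subsection{Application: Optimality Below the Threshold}

\Lower*

\begin{proof}
Choose a power of two $r\in[5\sqrt p,10\sqrt p)$. For small enough $c$ we have $16r^3\le nW$. We may assume $8r\le n$, since otherwise $n/\sqrt p=O(1)$. In both cases below, we pad the graph with isolated vertices to reach $n$. The critical paths remain unique shortest paths. Hence any hopset edge on a shortest path between the endpoints of a critical path replaces a subpath of it.

\paragraph{Case $8r^2\le n$.}
Let $\ell=\lfloor n/(8r^2)\rfloor\ge n/(16r^2)$, so that $r\le\ell W$. Take $K=\max\{r,\ell\}$. Every edge weight $a$ then satisfies $\ell\le a\le2\ell W$. Subdivide the edge into $\min\{a,2\ell\}$ edges with weights in $[W]$ that sum to $a$. The new graph has at most $8r^2\ell\le n$ vertices, and its critical paths have at least $r^3\ell$ edges in total.

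Consider a hopset edge whose subpath contains $g\ge0$ whole edges of $G_r$. It replaces at most $2\ell(g+2)$ edges. It serves at most $r$ critical paths, and at most $4r/g$ if $g\ge1$. So it replaces at most $12r\ell$ edges in total. Since $p\le r^2/25$, at least $r^3\ell/2$ edges are not replaced. Some critical pair therefore needs at least $r\ell/2\ge n/(32r)$ hops.

\paragraph{Case $8r^2>n$.}
Take $K=r$, and choose a power of two $k\in[4r^2/n,\,8r^2/n)$. Then $1\le k\le r$. Keep only the layers divisible by $k$, which contain at most $4r^2/k\le n$ vertices. The new edges are the segments of critical paths between consecutive kept layers, weighted by their lengths. These weights are at most $2rk\le16r^3/n\le W$.

The critical paths now have $r^3/k$ edges in total. A hopset edge that replaces $g$ edges serves at most $4r/(gk)$ critical paths, so it replaces at most $4r/k$ edges in total. Again at least half of the edges are not replaced, and some critical pair needs at least $r/(2k)\ge n/(16r)$ hops.

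In both cases the hopbound is $\Omega(n/r)=\Omega(n/\sqrt p)$.
\end{proof}

\end{document}
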